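\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\H}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\M}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\s}{\mathsf s}

\begin{document}

\title{Sharp nonembeddability of the Heisenberg group\\ at the endpoint $p=1$, and a converse}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $B_R$ be the ball of radius $R$ in the discrete Heisenberg group $\H$, and let $X$ be a Banach space whose modulus of convexity has power type $q$. We show that every embedding of $B_R$ into $L_1(X)$ has distortion at least a constant multiple of $(\log R)^{1/\max\{q,4\}}$, which is sharp. This follows from a Poincar\'e inequality that contains those of Lafforgue--Naor (for $p\le2$) and Naor--Young, and proves a conjecture of Naor and Young. We also show that, up to universal constants, the $L_p$ distortion of $B_R$ is
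$$(\log R)^{1/4}+(p-1)^{1/4}(\log R)^{1/2}\qquad(1\le p\le2).$$
Conversely, if $X$ is not superreflexive, then the balls $B_R$ embed with bounded distortion into quotients of $X$. In particular, $\H$ embeds bi-Lipschitzly into a space of type $2$ and cotype $2+\e$.
\end{abstract}

\section{Introduction}

Let $\H$ be the discrete Heisenberg group, with generators $a,b$, central commutator $c=aba^{-1}b^{-1}$, identity $e$ and left-invariant word metric $d_W$. The compression of a map $f$ from $\H$ to a Banach space is
$$\omega_f(t)=\inf\{\|f(x)-f(y)\|:\ d_W(x,y)\ge t\}.$$
All Banach spaces are real. The symbols $\lesssim,\gtrsim,\asymp$ hide only universal constants.

By a theorem of Pisier~\cite{P75}, every superreflexive space $X$ can be renormed so that, for some $q\ge2$ and $K\ge1$,
\begin{equation}\label{eq:UC}
\|x\|=\|y\|=1\implies\|x+y\|\le2-\left(\frac{\|x-y\|}{2K}\right)^q.
\end{equation}
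This condition persists when $q$ is increased, and $\R$ satisfies it with $q=2$, $K=1$. A space with $q$-convexity constant $K_q(X)$ in the sense of~\cite{ANT} satisfies it with $K=2K_q(X)$. For $p\in[1,2]$ put
$$\Theta=\Theta(p,q,K)=\begin{cases}K&\text{if }q\ge4,\\ \max\big\{K,\ K^{q/4}(p-1)^{\frac14-\frac1q}\big\}&\text{if }2\le q<4.\end{cases}$$
The case $p=1$, $q<4$ is excluded throughout; there one first raises $q$ to $4$. We write $L_p(X)$ for the Bochner space over an arbitrary measure space.

\begin{theorem}\label{thm:comp}
Suppose that $X$ satisfies~\eqref{eq:UC} and $p\in[1,2]$. Every $1$-Lipschitz map $f:\H\to L_p(X)$ satisfies
$$\left(\int_1^\infty\left(\frac{\omega_f(t)}{t}\right)^q\frac{dt}{t}\right)^{1/q}\lesssim\Theta.$$
In particular, for each $t\ge3$ some integer $n\in[t,t^2]$ has $\omega_f(n)/n\lesssim\Theta(\log n)^{-1/q}$.
\end{theorem}

For maps into $X$ itself, Austin, Naor and Tessera~\cite{ANT} obtained the last assertion with the bound $K(\log\log n/\log n)^{1/q}$. Lafforgue and Naor~\cite{LN} removed the iterated logarithm, and Ryoo~\cite{Ryoo} extended their theorem to groups of polynomial growth that are not virtually abelian. The target $L_1$ has required different methods. Nonembeddability is due to Cheeger and Kleiner~\cite{CK}, the first rate to Cheeger, Kleiner and Naor~\cite{CKN}, and the sharp exponent $4$ to Naor and Young~\cite{NY}. None of these results applies to a space such as $L_1(L_3)$.

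Theorem~\ref{thm:comp} comes from the following inequality, which is our main result.

\begin{theorem}\label{thm:main}
Suppose that $X$ satisfies~\eqref{eq:UC} and $p\in[1,2]$. Every finitely supported $f:\H\to X$ satisfies
\begin{equation}\label{eq:main}
\Bigg(\sum_{k=1}^\infty\frac1{k^{1+q/2}}\Big(\sum_{x\in\H}\|f(xc^k)-f(x)\|^p\Big)^{\frac qp}\Bigg)^{\frac1q}\lesssim\Theta\Big(\sum_{x\in\H}\sum_{s\in\{a,b\}}\|f(xs)-f(x)\|^p\Big)^{\frac1p}.
\end{equation}
\end{theorem}

Lafforgue and Naor proved~\eqref{eq:main} for $1<p\le q$, with a constant that blows up as $p\to1$. It is recorded in~\cite{Ryoo} as $\max\{K,(p-1)^{1/q-1}\}$. Theorem~\ref{thm:main} shows that for $q\ge4$ there is no blow-up, and that the inequality holds at $p=1$. The case $X=\R$, $p=1$, $q=4$ is the main inequality of~\cite{NY}, and our proof does not use it. For $X=\R$ and $q=2$ the constant improves from $(p-1)^{-1/2}$ to $(p-1)^{-1/4}$. In its continuous form (Theorem~\ref{thm:real}), this is Conjecture~1.4 of~\cite{NY}.

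Here is the idea of the proof for $X=\R$ and $p=1$. Average the horizontal gradient $\nabla f$ over finer and finer partitions. The $L_1$ norms of these averages increase and are bounded, so their increments $\Delta_j$ are summable. Where the increment is small, the averages have nearly constant direction, and $f$ varies little in the perpendicular direction. We compute vertical differences along commutator loops that are stretched by a factor $\kappa$ in that direction. This bounds the normalized vertical difference at scale $j$ by about $\kappa\Delta_j^{1/2}+\kappa^{-1}$, whose minimum over $\kappa$ is of order $\Delta_j^{1/4}$. To avoid logarithmic losses, the cells of each partition are shaped according to the preceding average.

Several ingredients have precedents. Telescoping the norms of averages is the device of~\cite{P75} and~\cite[Sec.~3]{ANT}. The link between a constant horizontal normal and vertical flatness underlies~\cite{FSSC,CK}. Boxes of large aspect ratio, and their role in producing the exponent $4$, were discovered in~\cite{NY}. Avoiding cell boundaries by random shifts follows~\cite{NTV}.

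\subsection{Bi-Lipschitz distortion of balls}

Let $B_R=\{x\in\H:d_W(e,x)\le R\}$, and let $c_Y(B_R)$ be the infimal distortion of an embedding of $B_R$ into $Y$.

\begin{theorem}\label{thm:dist}
If $X$ satisfies~\eqref{eq:UC}, $p\in[1,2]$ and $R\ge2$, then $c_{L_p(X)}(B_R)\gtrsim\Theta^{-1}(\log R)^{1/q}$. In particular,
$$c_{L_1(X)}(B_R)\gtrsim K^{-1}(\log R)^{1/\max\{q,4\}}.$$
\end{theorem}

The last bound is attained for $X=L_q$. Indeed, $L_1(L_q)$ contains $L_1$ and $L_q$, and we have $c_{L_1}(B_R)\lesssim(\log R)^{1/4}$ by~\cite{NY} and $c_{L_q}(B_R)\lesssim(\log R)^{1/q}$ by~\cite{Ass}.

\subsection{The case of $L_p$}

For $1<p\le2$, the bounds of~\cite{LN,NY} that grow like $\sqrt{\log R}$ are $\sqrt{(p-1)\log R}\lesssim c_{L_p}(B_R)\lesssim\sqrt{\log R}$. We improve both and close the gap.

\begin{theorem}\label{thm:Lp}
For all $p\in[1,2]$ and $R\ge2$,
$$c_{L_p}(B_R)\asymp(\log R)^{1/4}+(p-1)^{1/4}(\log R)^{1/2}.$$
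\end{theorem}

Taking $\log R\asymp1/(p-1)$ shows that for $X=\R$ the order of $\Theta$ as $p\to1$ is optimal for every $q\in[2,4)$. We do not claim that its joint dependence on $p$ and $K$ is optimal.

\subsection{Superreflexivity cannot be replaced by type or cotype}

The spaces $L_1(X)$ above have finite cotype but need not be superreflexive. It is therefore natural to ask whether finite cotype alone prevents $\H$ from embedding. It does not, and within classes closed under quotients the hypothesis of~\cite{ANT} is exactly the right one.

\begin{theorem}\label{thm:quot}
If $X$ is not superreflexive, then for every $R$ there is a quotient $Y$ of $X$ with $c_Y(B_R)\lesssim1$. Consequently, $X$ is superreflexive if and only if $\inf_Yc_Y(B_R)\to\infty$ as $R\to\infty$, where $Y$ ranges over the quotients of $X$.
\end{theorem}

\begin{corollary}\label{cor:type}
For every $\e\in(0,1)$, the group $\H$ embeds bi-Lipschitzly into a Banach space of type $2$ and cotype $2+\e$, and into a Banach space of type $2-\e$ and cotype $2$.
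\end{corollary}

One cannot take $\e=0$, since a space of type $2$ and cotype $2$ is isomorphic to a Hilbert space~\cite{Kw}.

\section{The real Heisenberg group}

Let $G=\R^2\times\R$, with product $(v,z)(v',z')=(v+v',z+z'+\frac12\det(v,v'))$. We realize $\H$ in $G$ by $a=(e_1,0)$ and $b=(e_2,0)$, and write $c^t=(0,t)$. Lebesgue measure is a bi-invariant Haar measure, and $\|\cdot\|_p$ refers to it. Let $d$ be the Carnot--Carath\'eodory metric, and $U_r$ its closed ball of radius $r$ about $e$. Recall that $d(e,(v,z))\asymp|v|+\sqrt{|z|}$, that $d\le d_W\lesssim d$ on $\H$, and that $|B_R|\asymp R^4$.

Let $\M$ be the space of linear maps $\R^2\to X$, with the operator norm. For smooth $f:G\to X$ define $\nabla f:G\to\M$ by $\nabla f(x)v=\frac d{dt}f(x\cdot(tv,0))|_{t=0}$, and put $\partial_if=(\nabla f)e_i$. Then $[\partial_1,\partial_2]=\partial_z$ commutes with $\partial_1$ and $\partial_2$.

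A $2\times2$ matrix $g$ with $\det g>0$ (possibly a positive scalar) gives the automorphism $\alpha_g(v,z)=(gv,(\det g)z)$. It is $\|g\|$-Lipschitz, and $\nabla(f\circ\alpha_g)=(\nabla f\circ\alpha_g)g$.

The cube $T=[0,1)^3$ is a fundamental domain for the left action of $\H$. For $\omega\in T$, let $\cT(g,\omega)$ be the tiling of $G$ by the sets $\alpha_g(\omega^{-1}\gamma T)$, $\gamma\in\H$. The \emph{position} of $x$ is the unique $y\in T$ with $x\in\alpha_g(\omega^{-1}\H y)$. If $\omega$ is uniformly distributed in $T$, then so is the position of any fixed $x$. Hence
\begin{equation}\label{eq:pad}
\Pr\big[x\,\alpha_g(U_r)\text{ is not contained in the tile of }x\big]\lesssim r.
\end{equation}
Cells of measure zero in a partition will be ignored.

Sections~\ref{sec:convex}--\ref{sec:proof} prove the continuous form of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:real}
If $X$ satisfies~\eqref{eq:UC} and $p\in[1,2]$, then every $f\in C_c^\infty(G;X)$ satisfies
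$$\left(\int_0^\infty\|f(\cdot\,c^t)-f\|_p^q\,\frac{dt}{t^{1+q/2}}\right)^{1/q}\lesssim\Theta\,\|\nabla f\|_p.$$
\end{theorem}

\section{A uniform convexity lemma for gradients}\label{sec:convex}

For $M\in\M$ put $\s(M)=\min_{|v|=1}\|Mv\|$ and $\mu(M)=\sqrt{\|M\|\s(M)}$. Suppose the minimum is attained at $u$, and let $(u,u^\perp)$ be a positively oriented orthonormal basis. The triangle inequality gives $\|Mu^\perp\|\ge\|M\|/2$ and
\begin{equation}\label{eq:axes}
\max\big\{\s(M)|v\cdot u|,\ \tfrac14\|M\||v\cdot u^\perp|\big\}\le\|Mv\|\le\s(M)|v\cdot u|+\|M\||v\cdot u^\perp|.
\end{equation}
So $\{v:\|Mv\|\le1\}$ has area $\asymp\mu(M)^{-2}$. Therefore $\mu(Mg)\asymp\mu(M)$ for all $g\in SL_2(\R)$.

Fix $F\in\M$ and $\kappa\ge1$. If $F\ne0$, let $u$ be as above for $F$, and put $\beta=\s(F)/\|F\|$ and $r=\min\{\kappa,\beta^{-1/2}\}$. Let $g=g(F,\kappa)\in SL_2(\R)$ have columns $ru$ and $r^{-1}u^\perp$. If $F=0$, let $g=I$. Call $(F,\kappa)$ \emph{regular} if $F\ne0$ and $\beta\ge\kappa^{-2}$. In that case $\|Fg\|\le8\s(Fg)$, by~\eqref{eq:axes}. Define a seminorm on $\M$ by
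$$E_{F,\kappa}(M)=\begin{cases}\min_{\lambda\in\R}\|(M-\lambda F)g\|&\text{if $(F,\kappa)$ is regular},\\ \|Mg\|&\text{otherwise}.\end{cases}$$
In the regular case, the minimizing $\lambda$ shows that $\s(Mg)\ge\frac18(\|Mg\|-E_{F,\kappa}(M))-E_{F,\kappa}(M)$. Since $\s(Mg)\le\mu(Mg)$, in both cases
\begin{equation}\label{eq:Emu}
\|Mg\|\lesssim E_{F,\kappa}(M)+\mu(M).
\end{equation}

Let $\Phi(M)$ be the average of $\|Mv\|$ over the unit circle. This is a norm on $\M$, and $\|M\|\lesssim\Phi(M)\le\|M\|$. For each $F$ choose a linear functional $\ell_F$ with $|\ell_F|\le\Phi$ and $\ell_F(F)=\Phi(F)$, taking $\ell_0=0$. For a large universal constant $C_0$ put
$$\eta(M,F)=(C_0K)^q\left(1-\frac{|\ell_F(M)|}{\Phi(M)}\right),\qquad\eta(0,F)=0.$$

\begin{lemma}\label{lem:convex}
For all $M,F\in\M$ and $\kappa\ge1$, with $\eta=\eta(M,F)$,
$$E_{F,\kappa}(M-F)\lesssim\|M\|\Big(\kappa\eta^{1/2}+\max\{1,\kappa^{4/q-1}\}\eta^{1/q}\Big)+\kappa^{-1}\|M-F\|.$$
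\end{lemma}

\begin{proof}
The case $F=0$ is trivial. For $F\ne0$ we first find $\lambda\in\R$ such that
\begin{equation}\label{eq:star}
\|(M-\lambda F)u\|+\beta\|M-\lambda F\|\lesssim\|M\|\big(\eta^{1/2}+\beta^{1-2/q}\eta^{1/q}\big).
\end{equation}
For this we may assume that $\|F\|=\|M\|=1$ and $\ell_F(M)\ge0$.

Write $\hat x=x/\|x\|$, and recall that $\|\hat x-\hat y\|\le2\|x-y\|/\|y\|$. For almost every $v$ we can define $\theta(v)=\|\widehat{Mv}-\widehat{Fv}\|$. The function $\tau\mapsto\|Mv+\tau Fv\|-\tau\|Fv\|$ is nonincreasing. By~\eqref{eq:UC}, its value at $\tau=\|Mv\|/\|Fv\|$ is at most $\|Mv\|(1-(\theta(v)/2K)^q)$. Letting $\tau\to\infty$ in $\ell_F(M)\le\Phi(M+\tau F)-\tau\Phi(F)$, we find that the average of $\|Mv\|\theta(v)^q$ over the circle is at most $(2K)^q(\Phi(M)-\ell_F(M))$. So, with $v_s=u+su^\perp$ and $C_0$ large enough,
\begin{equation}\label{eq:J}
\int_{-1}^1\|Mv_s\|\theta(v_s)^q\,ds\le5^{-q}\eta.
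\end{equation}
Put $t=\|Mu\|$.

\emph{Case 1: $t>100\beta$.} Let $s\in[t/10,t/5]$. Then $\widehat{Mv_{\pm s}}$ is within $2/5$ of $\widehat{Mu}$, and $\widehat{Fv_{\pm s}}$ is within $2/5$ of $\pm\widehat{Fu^\perp}$. Hence $\theta(v_s)+\theta(v_{-s})\ge2/5$. Also $\|Mv_{\pm s}\|\ge4t/5$. Thus~\eqref{eq:J} gives $t^2\lesssim\eta$, and~\eqref{eq:star} holds with $\lambda=0$.

\emph{Case 2: $t\le100\beta$.} If $\beta=0$, take $\lambda=0$. Otherwise let $M',F'$ be the compositions of $M,F$ with the matrix whose columns are $u/\beta$ and $u^\perp$. Then $\|M'\|\lesssim1$ and $\|F'w\|\asymp|w|$. Put $w_s=(1,s)$ and $\lambda_s=\|M'w_s\|/\|F'w_s\|$. We have $\|M'w_s-\lambda_sF'w_s\|=\|M'w_s\|\theta(v_{\beta s})$, so~\eqref{eq:J} yields
$$\left(\int_{-1}^1\|M'w_s-\lambda_sF'w_s\|^q\,ds\right)^{1/q}\lesssim\gamma:=(\eta/\beta^2)^{1/q}.$$
Choose $s_1\in[-1,-\frac12]$, $s_2\in[-\frac14,\frac14]$ and $s_3\in[\frac12,1]$ at which the norm in the integrand is $\lesssim\gamma$. The vector $w_{s_2}$ is a convex combination of $w_{s_1}$ and $w_{s_3}$ with coefficients at least $1/8$. Since $\|F'w\|\asymp|w|$, it follows that $|\lambda_{s_1}-\lambda_{s_2}|+|\lambda_{s_3}-\lambda_{s_2}|\lesssim\gamma$. Hence $\|M'-\lambda_{s_2}F'\|\lesssim\gamma$, which gives~\eqref{eq:star}.

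Now let $\Xi$ be the left side of~\eqref{eq:star}. If $(F,\kappa)$ is regular, then $E_{F,\kappa}(M-F)\le r\Xi$, where $r=\beta^{-1/2}\in[1,\kappa]$ and $r\beta^{1-2/q}=r^{4/q-1}$. This proves the lemma in that case. Otherwise $\beta<\kappa^{-2}$, and
$$\|(M-F)u\|\le\|(M-\lambda F)u\|+\beta\|(\lambda-1)F\|\le\Xi+\beta\|M-F\|.$$
So $E_{F,\kappa}(M-F)\le\kappa\Xi+2\kappa^{-1}\|M-F\|$, and $\kappa\beta^{1-2/q}\le\kappa^{4/q-1}$.
\end{proof}

\begin{lemma}\label{lem:mart}
Suppose that $\|\nabla f\|_p=1$. Let $\cP_1,\cP_2,\ldots$ be successively finer countable partitions of $G$ into bounded measurable sets. Let $F_j$ be the conditional expectation of $\nabla f$ given $\cP_j$, and let $F_0=0$. There are numbers $0=\tau_0\le\tau_1\le\cdots\le3(C_0K)^q$ such that for $i\le m$ and $\kappa\ge1$, with $\Delta=\tau_m-\tau_i$,
$$\|E_{F_i,\kappa}(F_m-F_i)\|_p\lesssim\kappa\Delta^{1/2}+\max\{1,\kappa^{4/q-1}\}\Delta^{1/q}+\frac1\kappa\min\left\{1,\sqrt{\frac{\Delta}{K^q(p-1)}}\right\}.$$
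For $p=1$ the minimum is read as $1$.
\end{lemma}

\begin{proof}
Put $\tau_j=(C_0K)^q\int(\Phi(F_j)^p+\|F_je_1\|^p+\|F_je_2\|^p)$. By Jensen's inequality each of the three integrals is nondecreasing in $j$ and at most $1$, and $\int|\ell_{F_i}(F_m)|^p\ge\int\Phi(F_i)^p$. Hence $\eta=\eta(F_m,F_i)$ satisfies
$$\int\Phi(F_m)^p\eta\le(C_0K)^q\int\big(\Phi(F_m)^p-|\ell_{F_i}(F_m)|^p\big)\le\Delta.$$
As $p\le2\le q$, H\"older's inequality gives $\|\Phi(F_m)\eta^{1/2}\|_p\le\Delta^{1/2}$ and $\|\Phi(F_m)\eta^{1/q}\|_p\le\Delta^{1/q}$. We also have $\|F_m-F_i\|_p\le2$. By Lemma~\ref{lem:convex}, it remains to show for $p>1$ that
\begin{equation}\label{eq:incr}
\|F_m-F_i\|_p\lesssim\Delta^{1/q}+\sqrt{\Delta/(K^q(p-1))}.
\end{equation}

Fix $k\in\{1,2\}$ and put $x=F_me_k$, $y=F_ie_k$. On each cell of $\cP_i$ let $y^*$ be a norming functional of $y$, taking $y^*=0$ and $\hat y=0$ where $y=0$. Put $\xi=y^*(x)$ and $\zeta=\|y\|$. Then $\zeta$ is the conditional expectation of $\xi$ (both vanish if $i=0$), and
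$$x-y=(x-\xi\hat y)+(\xi-\zeta)\hat y.$$
By~\eqref{eq:UC}, $\|x-\xi\hat y\|\le3K\|x\|(1-|\xi|/\|x\|)^{1/q}$. The argument above therefore gives $\|x-\xi\hat y\|_p\lesssim\Delta^{1/q}$.

For the scalar term we argue as in~\cite{RX}. Apply the inequality
$$\|\phi+\psi\|_p^2+\|\phi-\psi\|_p^2\ge2\|\phi\|_p^2+2(p-1)\|\psi\|_p^2$$
of~\cite{BCL} to $\phi=(\xi+\zeta)/2$ and $\psi=(\xi-\zeta)/2$. Since $\|\phi\|_p\ge\|\zeta\|_p$ and $\|\xi\|_p\le1$,
$$\tfrac12(p-1)\|\xi-\zeta\|_p^2\le\|\xi\|_p^2-\|\zeta\|_p^2\le2(\|\xi\|_p^p-\|\zeta\|_p^p)\le2\Delta/K^q.$$
This proves~\eqref{eq:incr}.
\end{proof}

\section{Estimates for vertical differences}

Call a seminorm $\cN$ on $\M$ \emph{admissible} if it is the operator norm, or if $\cN(M)=\min_\lambda\|M-\lambda F\|$ for some $F\ne0$ with $\|F\|\le8\s(F)$. Let $\mathcal V$ be the span of the seven functions $1,v_1,v_2,v_1^2,v_1v_2,v_2^2,z$ on $G$.

The first step of the next proof is a version of a lemma from~\cite[Ch.~1]{FS}. The second imitates the differential identity behind Korn's inequality.

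\begin{lemma}\label{lem:korn}
Let $\psi\in C_c^\infty(G)$ be orthogonal to $\mathcal V$. There are finitely many functions $\psi_\nu\in C_c^\infty(G)$ with mean zero, depending only on $\psi$, with the following property. For every admissible $\cN$ there are linear maps $A_\nu:\M\to X$ such that $\|A_\nu M\|\lesssim\cN(M)$ and
$$\int f\psi=\sum_\nu\int(A_\nu\nabla f)\psi_\nu\qquad\text{for all smooth }f:G\to X.$$
\end{lemma}

\begin{proof}
A test function with mean zero is a Euclidean divergence of test functions. Since $\partial_1=\partial_{v_1}-\frac{v_2}2\partial_z$, $\partial_2=\partial_{v_2}+\frac{v_1}2\partial_z$ and $\partial_z=[\partial_1,\partial_2]$, it lies in $\partial_1C_c^\infty+\partial_2C_c^\infty$. So this subspace has codimension one in $C_c^\infty$. Iterating, $\sum_{i,j,k}\partial_i\partial_j\partial_kC_c^\infty$ has codimension at most $1+2+4=7$. It is orthogonal to $\mathcal V$, so it equals the annihilator of $\mathcal V$. Write $\psi=\sum\partial_k\partial_j\partial_i\psi_{ijk}$.

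By integration by parts, it suffices to write each $\partial_i\partial_j\partial_kf$ as $\sum_{l,m}\partial_l\partial_m(A_{ijklm}\nabla f)$, with $\|A_{ijklm}M\|\lesssim\cN(M)$. The $\psi_\nu$ are then the functions $\partial_m\partial_l\psi_{ijk}$. For the operator norm there is nothing to prove.

In the other case normalize $\|F\|=1$, and choose $y_1^*,y_2^*\in X^*$ of norm at most $8$ with $y_i^*(Fe_j)=\delta_{ij}$. The map $\Pi M=M-y_1^*(Me_1)F$ has norm at most $9$ and annihilates $F$, so $\|\Pi M\|\le9\cN(M)$. Put $\lambda=y_1^*(\partial_1f)$, $H=\Pi\nabla f$ and $w_i=y_i^*f$. Then
$$\partial_kf=\lambda Fe_k+He_k,\qquad\partial_jw_i=\delta_{ij}\lambda+y_i^*(He_j).$$
Let $\equiv$ denote equality modulo linear combinations, with universal coefficients, of the functions $\partial_l\partial_my_i^*(He_j)$. Because $\partial_z$ is central,
$$\partial_1^2\partial_2-2\partial_1\partial_2\partial_1+\partial_2\partial_1^2=0,\qquad\partial_2^2\partial_1-2\partial_2\partial_1\partial_2+\partial_1\partial_2^2=0.$$
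Applying these operators to $w_1$ and $w_2$ gives
$$\partial_1^2\lambda\equiv0,\qquad\partial_2^2\lambda\equiv0,\qquad\partial_2\partial_1\lambda\equiv2\partial_1\partial_2\lambda,\qquad\partial_1\partial_2\lambda\equiv2\partial_2\partial_1\lambda.$$
Thus $\partial_i\partial_j\lambda\equiv0$ for all $i,j$. Substituting this into $\partial_i\partial_j\partial_kf=(\partial_i\partial_j\lambda)Fe_k+\partial_i\partial_jHe_k$ finishes the proof.
\end{proof}

Write $D_tf(x)=f(xc^{2t})-2f(xc^t)+f(x)$.

\begin{lemma}\label{lem:local}
There is a universal $\rho\ge1$ with the following property. Let $Q\subseteq G$ be measurable, and put $Q^\circ=\{x:xU_\rho\subseteq Q\}$. Let $\mathcal Q_0,\mathcal Q_1,\ldots$ be successively finer countable measurable partitions of $Q$, the cells of $\mathcal Q_k$ having diameter at most $D4^{-k}$. Let $f\in C_c^\infty(G;X)$, and let $F^{(k)}$ be the conditional expectation of $\nabla f$ given $\mathcal Q_k$. Then for every admissible $\cN$ and every $M_0\in\M$,
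$$\|D_1f\|_{L_p(Q^\circ)}\le C(D)\sum_{k\ge0}(k+1)4^{-k}n_k,\qquad\text{where }n_k=\|\cN(F^{(k)}-M_0)\|_{L_p(Q)},$$
and $C(D)$ depends only on $D$.
\end{lemma}

\begin{proof}
Fix $\phi\in C_c^\infty(G)$ with $\int\phi P=P(e)$ for all $P\in\mathcal V$. The functions $\psi=4^4\phi\circ\alpha_4-\phi$ and $\psi'(y)=\phi(yc^{-2})-2\phi(yc^{-1})+\phi(y)$ are orthogonal to $\mathcal V$. Write $I_k^\psi(x)=\int f(x\alpha_{4^{-k}}(y))\psi(y)\,dy$. Then $f=I_0^\phi+\sum_{k\ge0}I_k^\psi$, and so
$$D_1f=I_0^{\psi'}+\sum_{k\ge0}D_1I_k^\psi.$$
By Lemma~\ref{lem:korn},
$$I_k^\psi(x)=4^{-k}\sum_\nu\int A_\nu(\nabla f(y)-M_0)\,\psi_{\nu,k}(x^{-1}y)\,dy,\qquad\psi_{\nu,k}=4^{4k}\psi_\nu\circ\alpha_{4^k}.$$
For $\rho$ large and $x\in Q^\circ\{e,c,c^2\}$, the integrand is supported in $Q$. On $Q$ we have the uniformly convergent expansion $\nabla f=F^{(k)}+\sum_{m\ge k}(F^{(m+1)}-F^{(m)})$.

The $m$-th difference has mean zero on each cell of $\mathcal Q_m$. In the corresponding integral we may therefore subtract from $\psi_{\nu,k}(x^{-1}\cdot)$ its average on each such cell. What remains is bounded by $C4^{4k}4^{k-m}$ and supported in $Q\cap xU_{C4^{-k}}$, where $C$ depends only on $D$. By Young's inequality,
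$$\|D_1I_k^\psi\|_{L_p(Q^\circ)}\le C'(D)\,4^{-k}\Big(n_k+\sum_{m\ge k}4^{k-m}(n_m+n_{m+1})\Big).$$
The bound for $k=0$ also holds for $I_0^{\psi'}$. Now sum over $k$.
\end{proof}

\section{Proof of Theorem~\ref{thm:real}}\label{sec:proof}

Normalize $\|\nabla f\|_p=1$. We will choose universal constants $\Lambda\ge4$, $N\ge1$ and $A\ge8$, in this order. Until $A$ is chosen, no implicit constant depends on it. Put
$$s_j=(4\Lambda)^{-j}\quad(j\ge0),\qquad V_j=\|D_{s_j^2}f\|_p/s_j\quad(j\ge1).$$
A commutator loop joins $e$ to $c^t$ with length $4\sqrt t$, so $V_j\le8$. Since $f\in C_c^\infty$, the sequence $V$ decays geometrically. Our goal is
\begin{equation}\label{eq:goal}
\|V\|_{\ell_q}\lesssim\Theta.
\end{equation}

\subsection{An adaptive filtration}

For $j\ge0$ put $w_j=\sup_{i\ge1}2^{-|i-j|}V_i$, so that $0<w_j\le8$ and $\|w\|_{\ell_q}\le3\|V\|_{\ell_q}$. If $q<4$, put $\bar\kappa=\max\{1,(K^q(p-1))^{-1/4}\}$ and $\Gamma=\bar\kappa^{4/q-1}$. If $q\ge4$, put $\bar\kappa=\infty$ and $\Gamma=1$. In both cases $K\Gamma=\Theta$. Define $\kappa_j=\min\{\bar\kappa,A/w_j\}$. Then
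\begin{equation}\label{eq:kappa}
\kappa_j\ge1,\qquad\max\{1,\kappa_j^{4/q-1}\}\le\Gamma,\qquad w_i\le2^{|i-j|}w_j,\qquad\kappa_i\le2^{|i-j|}\kappa_j.
\end{equation}

We construct partitions $\cP_j$, and functions $F_j,g_j,h_j$ that are constant on the cells of $\cP_j$. Start with $\cP_0=\{G\}$, $F_0=0$ and $g_0=h_0=I$.

For $j\ge1$, obtain $\cP_j$ by cutting each cell of $\cP_{j-1}$ with the tiling $\cT(Ns_{j-1}h_{j-1},\omega_{j-1})$. The shifts $\omega_i$ are chosen in Section~\ref{sec:shifts}. Let $F_j$ be the conditional expectation of $\nabla f$ given $\cP_j$, and let $g_j=g(F_j,\kappa_j)$. We would like the next tiles to have shape $g_j$, but we let the shape change only at bounded speed. Write
$$h_{j-1}^{-1}g_j=O\operatorname{diag}(r,r^{-1})O',\qquad O,O'\in SO_2(\R),\quad r\ge1.$$
Put $h_j=g_j$ if $r\le\Lambda$, and $h_j=h_{j-1}O\operatorname{diag}(\Lambda,\Lambda^{-1})$ if $r>\Lambda$. Then $h_j\in SL_2(\R)$ and
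\begin{equation}\label{eq:nest}
\|(s_ih_i)^{-1}s_jh_j\|\le4^{i-j}\qquad(i\le j).
\end{equation}
At each point of $G$ define seminorms on $\M$ by $E_i=E_{F_i,\kappa_i}$ and $S_j=\sum_{i=0}^j\Lambda^{i-j}E_i$.

\begin{claim}\label{cl:lag}
If $\Lambda$ is large enough, then for each cell of $\cP_j$, $j\ge1$, there is an admissible $\cN$ such that $\cN(Mh_j)\lesssim S_j(M)$ for all $M\in\M$.
\end{claim}

\begin{proof}
If $h_j=g_j$, then $M\mapsto E_j(Mg_j^{-1})$ is admissible and we are done. Suppose that $h_j\ne g_j$. We show that the operator norm works.

Estimating the two columns separately gives $\|Mh_i\|\le\|Mg_i\|+\Lambda^{-1}\|Mh_{i-1}\|$ for every $i\ge1$. By iteration and~\eqref{eq:Emu},
\begin{equation}\label{eq:lag}
\|Mh_i\|\le C(S_i(M)+\mu(M)),
\end{equation}
with $C$ independent of $\Lambda$. It therefore suffices to prove that $\mu(M)\le\Lambda S_j(M)$.

If this fails, then $S_{j-1}(M)$ and $E_j(M)$ are both less than $\mu(M)$. By~\eqref{eq:lag} and~\eqref{eq:Emu},
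$$\Lambda<\|h_{j-1}^{-1}g_j\|\le\frac{\|Mg_j\|}{\s(Mh_{j-1})}=\frac{\|Mg_j\|\,\|Mh_{j-1}\|}{\mu(Mh_{j-1})^2}\le C',$$
with $C'$ independent of $\Lambda$. Take $\Lambda\ge C'$.
\end{proof}

\subsection{The estimate at one scale}\label{sec:shifts}

Suppose that $\cP_i$ has been built. For $j>i$, let $Z_{i,j}$ be the set of those $x$ for which $x\,\alpha_{s_ih_i(x)}(U_{\rho4^{i-j}})$ is not contained in the tile of $x$ in $\cT(Ns_ih_i(x),\omega_i)$. If $\omega_i$ is uniformly random, then $\Pr[x\in Z_{i,j}]\lesssim4^{i-j}/N$ by~\eqref{eq:pad}. For $N$ large, Markov's inequality and a union bound over $j$ give a choice of $\omega_i$ such that
$$\int_{Z_{i,j}}\|D_{s_j^2}f\|^p\le2^{i-j-1}\|D_{s_j^2}f\|_p^p\qquad\text{for all }j>i.$$
Fix this choice, and continue the construction.

For every $j\ge1$, the complement of $\bigcup_{i<j}Z_{i,j}$ now carries at least half of $\|D_{s_j^2}f\|_p^p$. By~\eqref{eq:nest}, if $x$ is in this complement and $Q\in\cP_j$ is its cell, then $x\,\alpha_{s_jh_j}(U_\rho)\subseteq Q$.

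Fix $Q\in\cP_j$ and write $\alpha=\alpha_{s_jh_j}$. Apply Lemma~\ref{lem:local} to the function $s_j^{-1}f\circ\alpha$ on the set $\alpha^{-1}Q$, with $M_0=F_jh_j$ and the seminorm of Claim~\ref{cl:lag}. Take $\mathcal Q_k$ to be the pullback of $\cP_{j+1+k}$; by~\eqref{eq:nest} its cells have diameter at most $N4^{-k}\operatorname{diam}T$. Summing over $Q$ with Minkowski's inequality, we get
$$V_j\lesssim\sum_{m>j}(m-j)4^{j-m}\|S_j(F_m-F_j)\|_p.$$

Let $\Delta_{i,m}=\tau_m-\tau_i$ be as in Lemma~\ref{lem:mart}, and apply that lemma with $\kappa=\kappa_i$. Its last term is at most $w_i/A$ if $\kappa_i=A/w_i$. If instead $\kappa_i=\bar\kappa$, it is at most $\kappa_i\Delta_{i,m}^{1/2}$, by the definition of $\bar\kappa$. Also $E_i(F_m-F_j)\le E_i(F_m-F_i)+E_i(F_j-F_i)$. Hence, for $i\le j<m$,
$$\|E_i(F_m-F_j)\|_p\lesssim w_i/A+\kappa_i\Delta_{i,m}^{1/2}+\Gamma\Delta_{i,m}^{1/q}.$$
Using~\eqref{eq:kappa}, $\Lambda\ge4$ and H\"older's inequality, we conclude that
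\begin{equation}\label{eq:scale}
V_j\lesssim\frac{w_j}A+\kappa_j\bar\Delta_j^{1/2}+\Gamma\bar\Delta_j^{1/q},\qquad\text{where }\bar\Delta_j=\sum_{i\le j<m}2^{i-m}\Delta_{i,m}.
\end{equation}

\subsection{Summation over scales}

Telescoping gives $\sum_j\bar\Delta_j\le3(C_0K)^q\sum_kk^22^{-k}$. Thus $\|\bar\Delta^{1/q}\|_{\ell_q}\lesssim K$.

If $\Gamma\bar\Delta_j^{1/q}\ge w_j/A$, then $V_j\le w_j\le A\Gamma\bar\Delta_j^{1/q}$. Otherwise, since $w_j/A\le1/\kappa_j$,
$$\kappa_j\bar\Delta_j^{1/2}\le\kappa_j\Big(\frac{w_j}{A\Gamma}\Big)^{q/2}\le\Big(\frac{\kappa_j^{4/q-1}}\Gamma\Big)^{q/2}\frac{w_j}A\le\frac{w_j}A,$$
and~\eqref{eq:scale} gives $V_j\le Cw_j/A$ with $C$ universal. Altogether,
$$\|V\|_{\ell_q}\le\frac{3C}A\|V\|_{\ell_q}+A\Gamma\|\bar\Delta^{1/q}\|_{\ell_q}.$$
The choice $A=\max\{8,6C\}$ proves~\eqref{eq:goal}.

Put $W(t)=\|D_tf\|_p/\sqrt t$. Applied to $f\circ\alpha_r$, the bound~\eqref{eq:goal} says that $(\sum_{j\ge1}W(r^2s_j^2)^q)^{1/q}\lesssim\Theta$ for every $r>0$. Integrate the $q$-th power with respect to $dr/r$ over $[r_0,4\Lambda r_0]$ and let $r_0\to\infty$. This gives $\|W\|_{L_q(dt/t)}\lesssim\Theta$.

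Finally, the function $\Omega(t)=\|f(\cdot\,c^t)-f\|_p/\sqrt t$ belongs to $L_q(dt/t)$ and satisfies Marchaud's inequality $\Omega(t)\le2^{-1/2}\Omega(2t)+W(t)/2$. Hence $\|\Omega\|_{L_q(dt/t)}\lesssim\Theta$.\qed

\section{Deduction of Theorems~\ref{thm:comp}, \ref{thm:main} and~\ref{thm:dist}}

Fix a nonnegative $\chi\in C_c^\infty(G)$ that equals $1$ near $e$ and satisfies $\sum_{\gamma\in\H}\chi(\gamma^{-1}x)=1$. For finitely supported $f:\H\to X$, put $\tilde f(x)=\sum_\gamma\chi(\gamma^{-1}x)f(\gamma)$.

On $\gamma T$ we have $\|\nabla\tilde f\|\lesssim\max_{h\in B_C}\|f(\gamma h)-f(\gamma)\|$ for a universal $C$. So $\|\nabla\tilde f\|_p$ is at most a constant multiple of the gradient term in~\eqref{eq:main}. There is also a universal $\delta>0$ such that $\tilde f(xc^t)-\tilde f(x)=f(\gamma c^k)-f(\gamma)$ whenever $x\in\gamma U_\delta$ and $|t-k|\le\delta$. Thus Theorem~\ref{thm:real} implies Theorem~\ref{thm:main}. Since $p\le q$, Minkowski's inequality shows that~\eqref{eq:main} then also holds for functions with values in $L_p(X)$.

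Now let $f:B_R\to L_p(X)$ be $1$-Lipschitz, with $f(e)=0$. Multiply $f$ by $\min\{1,2-2d_W(e,\cdot)/R\}$ and extend it by zero. The result is $O(1)$-Lipschitz on $\H$ and agrees with $f$ on $B_{R/2}$. Apply~\eqref{eq:main} to it, keeping on the left only the terms with $x\in B_{R/4}$ and $k\le\delta R^2$, for a small universal $\delta$. Since $|B_{R/4}|\asymp|B_{R+1}|$,
$$\Bigg(\sum_{k\le\delta R^2}\frac1{k^{1+q/2}}\min_{x\in B_{R/4}}\|f(xc^k)-f(x)\|^q\Bigg)^{1/q}\lesssim\Theta.$$
As $d_W(e,c^k)\asymp\sqrt k$, this gives Theorem~\ref{thm:dist}. Letting $R\to\infty$ gives Theorem~\ref{thm:comp}.\qed

\section{Embeddings into $L_p$}

The lower bound in Theorem~\ref{thm:Lp} is Theorem~\ref{thm:dist} for $X=\R$, with $q=4$ and with $q=2$. For the upper bound we use a randomized variant of the construction in~\cite{NY}, which superposes elongated bumps at many scales. Here the height of each bump is proportional to the current gradient.

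Let $\sigma\le1/8$ and $\e_0$ be small universal constants. For an integer $n\ge1$ put
$$\kappa=\min\{n,1/(p-1)\}^{1/4},\qquad\e=\e_0\kappa/\sqrt n.$$
Note that $\e\kappa\le\e_0$.

\begin{lemma}\label{lem:emb}
There is an $O(1)$-Lipschitz map $f:G\to L_p$ such that $\|f(xc^t)-f(x)\|\gtrsim\e\sqrt t$ for all $x\in G$ and $t\in[\sigma^{2n}/2,1/2]$.
\end{lemma}

\begin{proof}
We regard gradients of real functions as row vectors. For $F\ne0$ let $g(F)=g(F,\kappa)$, choosing $u$ so that $u^\perp=F/|F|$. Define a norm by
$$|H|_F=\frac{\kappa|Hg(F)|}{|F|}=\frac{\sqrt{\kappa^4(Hu)^2+(Hu^\perp)^2}}{|F|}.$$
If $|F'-F|_F\le1/10$, then the angle between $F$ and $F'$ is at most $1/(9\kappa^2)$. It follows that
\begin{equation}\label{eq:stable}
\|g(F)^{-1}g(F')\|\le2\qquad\text{and}\qquad|\cdot|_{F'}\le2|\cdot|_F.
\end{equation}

\emph{Construction.} Fix a nonzero $\chi\in C_c^\infty((0,1)^2\times(\frac12,1))$. Take independent uniform shifts $\omega_j\in T$ and signs $\zeta_j\in\{\pm1\}$. Start with $f_0(v,z)=v_1$ and $\cP_0=\{G\}$. Given $f_j$ and $\cP_j$, let $F_j$ be the average of $\nabla f_j$ on each cell, with $F_0=\nabla f_0$. Obtain $\cP_{j+1}$ by cutting each cell with $\cT(\sigma^jg(F_j),\omega_j)$.

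If the tile of $x$ lies entirely in its cell of $\cP_j$, and $y$ is the position of $x$, put $\phi_j(x)=\e\sigma^j|F_j|\chi(y)$. Otherwise put $\phi_j(x)=0$. This function is smooth, and $|\nabla\phi_j|_{F_j}\lesssim\e\kappa$. Set $f_{j+1}=f_j+\zeta_j\phi_j$.

We claim that $|\nabla f_j-F_j|_{F_j}\le1/20$. If this holds at all levels $i<j$, then $|F_{i+1}-F_i|_{F_i}\le1/10$, and~\eqref{eq:stable} applies to consecutive levels. So the level-$i$ positions of the points of a cell of $\cP_j$ form a set of diameter $\lesssim(2\sigma)^{j-1-i}$. The oscillation of $\nabla\phi_i$ on that cell, measured in $|\cdot|_{F_j}$, is therefore $\lesssim\e\kappa(4\sigma)^{j-1-i}$. Summing over $i$ proves the claim for small $\e_0$. In particular $|\nabla f_j|\asymp|F_j|$ and $|\nabla f_{j+1}|\le2|\nabla f_j|$.

\emph{Lipschitz bound.} Put $F=\nabla f_j(x)$ and $H=\nabla\phi_j(x)$. By~\eqref{eq:stable}, $|H|\lesssim\e\kappa|F|$, and the component of $H$ orthogonal to $F$ is $\lesssim\e\kappa^{-1}|F|$. The Hessian of $|\cdot|^p$ at $F$ has tangential eigenvalue $p|F|^{p-2}$ and radial eigenvalue $p(p-1)|F|^{p-2}$. By Taylor's formula,
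$$\tfrac12\big(|F+H|^p+|F-H|^p\big)\le|F|^p\big(1+C\e^2(\kappa^{-2}+(p-1)\kappa^2)\big)\le|F|^p(1+2C/n).$$
Hence $\E|\nabla f_n(x)|^p\lesssim1$. So the map $f$ that sends $x$ to the random variable $f_n(x)\in L_p$ is $O(1)$-Lipschitz.

\emph{Vertical differences.} Choose $j<n$ with $\tau=t/\sigma^{2j}\in[\sigma^2/2,1/2]$. Because the signs are independent and symmetric,
$$\|f(xc^t)-f(x)\|\ge\E|\phi_j(xc^t)-\phi_j(x)|.$$
For $i<j$, let $W_i$ be the event that $x\,\alpha_{\sigma^ig(F_i)}(U_r)$ leaves the level-$i$ tile of $x$, where $r=(2\sigma)^{j-i}\operatorname{diam}T$. Let $W$ be the event that no $W_i$ occurs. It is determined before $\omega_j$ is chosen, and on $W$ the level-$j$ tile of $x$ lies in its cell of $\cP_j$.

The level-$j$ position of $x$ is uniform. By compactness, $\int_{T\cap Tc^{-\tau}}|\chi(yc^\tau)-\chi(y)|\,dy\gtrsim1$ for our range of $\tau$. Thus
$$\E|\phi_j(xc^t)-\phi_j(x)|\gtrsim\e\sigma^j\,\E\big[|\nabla f_j(x)|\mathbf 1_W\big].$$
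The sequence $\nabla f_i(x)$ is a martingale, so $\E|\nabla f_i(x)|$ is nondecreasing and at least $1$. By~\eqref{eq:pad},
$$\sum_{i<j}\E\big[|\nabla f_j(x)|\mathbf 1_{W_i}\big]\le C\sum_{i<j}(4\sigma)^{j-i}\,\E|\nabla f_i(x)|\le\tfrac12\E|\nabla f_j(x)|$$
if $\sigma$ is small. Hence $\E[|\nabla f_j(x)|\mathbf 1_W]\ge1/2$.
\end{proof}

If $x,y\in B_R$ and $x^{-1}y=(v,z)$, then $z=0$ or $\frac12\le|z|\lesssim R^2$. Choose $r\asymp1/R$ and $n\asymp\log R$ so that $r^2|z|\in[\sigma^{2n}/2,1/2]$ whenever $z\ne0$. Lemma~\ref{lem:emb} gives
$$r^{-1}\|f(\alpha_rx)-f(\alpha_ry)\|\ge C^{-1}\e\sqrt{|z|}-C|v|.$$
Adjoin the projection $G\to\R^2$ to the map $r^{-1}f\circ\alpha_r$. This embeds $B_R$ into $L_p\oplus_p\ell_p^2$ with distortion
$$\lesssim1/\e\asymp\max\{n^{1/4},(p-1)^{1/4}n^{1/2}\}.$$
Theorem~\ref{thm:Lp} follows.\qed

\section{Embeddings into quotients}

We use James's theorem~\cite{J}. If $X$ is not superreflexive, then for every $L$ there are $z_0,\ldots,z_L$ in the unit ball of $X$ and $z_0^*,\ldots,z_L^*$ in the unit ball of $X^*$ with $z_k^*(z_{k'})=\frac12\mathbf 1_{k\le k'}$. Bourgain~\cite{B} used these sequences to embed trees. We use them to factor the gradients of Assouad's bump functions~\cite{Ass}.

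\begin{proof}[Proof of Theorem~\ref{thm:quot}]
For $j\ge0$ let $N_j$ be a maximal $2^j$-separated subset of $(\H,d_W)$, so that $N_0=\H$. Assign to each point of $N_j$ a parent in $N_{j+1}$ at distance at most $2^{j+1}$. Grouping the points of $\H$ by their ancestor in $N_j$ gives nested partitions $\mathcal D_j$, whose cells have diameter $\lesssim2^j$. A ball of radius $O(2^j)$ meets $O(1)$ cells of $\mathcal D_j$.

\emph{Test functions.} Fix $\chi\in C_c^\infty(G)$ that equals $1$ on $U_1$. For $j\ge1$, the test functions of level $j$ are $x\mapsto2^j\chi(\alpha_{2^{-j}}(w^{-1}x))$, for $w\in N_j$. Those of level $0$ are the indicators of points. There is a finite family $\mathcal A$ of test functions with
\begin{equation}\label{eq:sep}
\max_{\phi\in\mathcal A}|\phi(x)-\phi(y)|\gtrsim d_W(x,y)\qquad(x,y\in B_R).
\end{equation}

Let $\phi\in\mathcal A$ have level $j$, and let $s\in\{a,b\}$. The function $\psi(x)=\phi(xs)-\phi(x)$ on $\H$ is $O(1)$ and is supported in a ball of radius $O(2^j)$. Since $\chi$ is smooth, $\psi$ is $O(2^{-j})$-Lipschitz. Taking martingale differences, for each $Q\in\mathcal D_j$ we can write
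$$\psi\mathbf 1_Q=\sum_{m=0}^j\psi_{Q,m},$$
where $\psi_{Q,m}$ is supported on $Q$, is constant on the cells of $\mathcal D_{j-m}$, and is $O(2^{-m})$. For given $Q$ and $s$, only $O(1)$ functions $\phi$ of level $j$ have $\psi\mathbf 1_Q\ne0$. Label them by distinct integers $l\le C$.

\emph{Orderings.} Consider indices $\iota=(s,l,m,r)$ with $0\le r\le m$, where $m$ is at most the largest level in $\mathcal A$. If the level $j$ of $\phi$ satisfies $j\ge m$ and $j\equiv r\pmod{m+1}$, let $h_{\iota,\phi}$ be the sum of $\psi_{Q,m}$ over those $Q$ for which $\phi$ has label $l$. Otherwise let $h_{\iota,\phi}=0$. Then $\phi(xs)-\phi(x)$ is the sum of $h_{\iota,\phi}(x)$ over all $\iota$ with first entry $s$.

For each $\iota$ we order $B_{2R}$ lexicographically, from large cells to small ones, using the levels $j\equiv r\pmod{m+1}$. Inside $Q\in\mathcal D_j$, arrange the subcells from $\mathcal D_{j-m-1}$ (the points, if $j\le m$) by increasing value of the function $\psi_{Q,m}$ with label $l$. If there is no such function, arrange them arbitrarily. Each such $Q$ becomes an interval on which that function is monotone.

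Let $n=|B_{2R}|$, and let $\nu_\iota:B_{2R}\to\{1,\ldots,n\}$ be the rank in this order. Each $h_{\iota,\phi}$ has $O(1)$ monotone pieces, so on $B_{2R}$,
$$h_{\iota,\phi}(x)=\sum_{i\le\nu_\iota(x)}\lambda_{\iota,\phi,i},\qquad\text{where }\sum_i|\lambda_{\iota,\phi,i}|\lesssim2^{-m}.$$

\emph{Factorization.} Number the indices $\iota$ by $0,1,2,\ldots$, and take a sufficiently long James sequence. For $1\le i\le n$ put $z_{\iota,i}=z_{\iota n+i}-z_{\iota n}$ and $z_{\iota,i}^*=2z_{\iota n+i}^*$. Then $z_{\iota,i}^*(z_{\iota',i'})=\mathbf 1_{\iota=\iota'}\mathbf 1_{i\le i'}$. Define
$$\xi_{x,s}=\sum_{\iota=(s,l,m,r)}2^{-m/2}z_{\iota,\nu_\iota(x)},\qquad\xi_\phi^*=\sum_\iota2^{m/2}\sum_i\lambda_{\iota,\phi,i}z_{\iota,i}^*,$$
where $s$ is fixed in the first sum. Both have norm $\lesssim\sum_m(m+1)2^{-m/2}\lesssim1$, and
$$\xi_\phi^*(\xi_{x,s})=\phi(xs)-\phi(x).$$

Let $Y=X/\bigcap_{\phi\in\mathcal A}\ker\xi_\phi^*$. Summing along a path shows that for each $x\in B_{2R}$ there is a unique $f(x)\in Y$ with $\xi_\phi^*(f(x))=\phi(x)-\phi(e)$ for all $\phi\in\mathcal A$. If $x,xs\in B_{2R}$, then $f(xs)-f(x)$ is the image of $\xi_{x,s}$ in $Y$. Geodesics between points of $B_R$ stay in $B_{2R}$, so $f$ is $O(1)$-Lipschitz on $B_R$. By~\eqref{eq:sep}, $\|f(x)-f(y)\|\gtrsim d_W(x,y)$ there.

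The remaining implication follows from Theorem~\ref{thm:dist} with $p=2$, because~\eqref{eq:UC} passes to quotients.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:type}]
Pisier and Xu~\cite{PX} (see also~\cite[Ch.~12]{Pbook}) constructed a nonreflexive space $X$ of type $2$ and cotype $2+\e$. By~\cite{P82}, a space of nontrivial type has cotype $q$ if and only if its dual has type $q/(q-1)$. So $X^*$ is a nonreflexive space of type $2-\e$ and cotype $2$. Type passes to subspaces and quotients, so by the same duality the quotients of either space inherit its type and cotype with uniform constants. Apply Theorem~\ref{thm:quot} to either space, and take an ultraproduct of the resulting quotients as $R\to\infty$.
\end{proof}

\end{document}
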